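\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\bc}{{\mathbf{c}}}
\newcommand{\bd}{{\mathbf{d}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\tpsi}{\widetilde{\psi}}
\newcommand{\oU}{\overline{U}}
\newcommand{\oT}{\overline{T}}

\begin{document}
\title[The complete $\bc\bd$-index is non-negative]{The complete $\bc\bd$-index of a Bruhat interval is non-negative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Billera and Brenti that the complete
$\bc\bd$-index of a Bruhat interval in any Coxeter group has
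non-negative coefficients. The same holds for the contribution of each
flipclass of paths. We also prove Karu's strong flip condition for
separable reflection orders, which exist in every Coxeter group and
include all reflection orders of the finite ones. Hence every
coefficient counts an explicit set of paths. The proof rotates a
reflection order into its reverse and reduces to a computation in
dihedral groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $[u,v]$, with $u<v$, be a Bruhat interval in a Coxeter group $W$. By
recording the ascents and descents along all paths from $u$ to $v$ in
the Bruhat graph, Billera and Brenti \cite{BB} obtained a
non-commutative polynomial $\tpsi_{u,v}(\bc,\bd)$, the complete
$\bc\bd$-index. They expressed the Kazhdan--Lusztig polynomial of the
interval through its coefficients and conjectured that none of these
coefficients is negative \cite[Conjecture~6.1]{BB}. We prove this
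conjecture for all Coxeter groups (Corollary~\ref{cor-BB}).

Several cases were known. The terms of top degree form the ordinary
$\bc\bd$-index of the interval, and they are non-negative by Karu's
theorem on Gorenstein* posets \cite{Karu-F}. Blanco computed the
dihedral case \cite{Blanco-D} and treated the terms of lowest degree
when only one shortest path is ascending \cite{Blanco-S}. The work
closest to ours is \cite{Karu}. There Karu attaches a set of paths
$T_M(u,v)$ to each monomial $M$ and shows that its size is the
coefficient of $M$, provided that a conjectural flip condition holds.
Using a theorem of Dyer \cite{Dyer-C}, he verifies the condition when
$\bd$ occurs at most once in $M$. Fan and He \cite{FH} later proved
non-negativity for the monomials $\bd\bc^i\bd\bc^j$.

Our main result, Theorem~\ref{thm-main}, is stronger than the
conjecture. The paths from $u$ to $v$ fall into the flipclasses of
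Esposito, Marietti and Stella \cite{EM,EMS}. Take one flipclass, and in
it the paths whose first label is at most a given reflection. We show
that their ascent-descent words add up to
\[ f(\bc,\bd)+A\,g(\bc,\bd),\]
where $f$ and $g$ both have non-negative coefficients. Here the
reflection order is assumed to be separable, which means that on finite
sets of roots its initial segments are cut out by hyperplanes. Every
Coxeter group has such orders, and $\tpsi_{u,v}$ may be computed with
any reflection order, so the conjecture follows without any assumption.

The non-negativity of $g$ gives Karu's strong flip condition for
separable orders, and in particular for all reflection orders of finite
groups. Thus $|T_M(u,v)|$ is the coefficient of $M$ for every monomial
(Theorem~\ref{thm-flip}). We do not settle the flip condition for
non-separable orders of infinite groups. As further consequences, we
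prove the conjecture of Ferroni, Matherne and Vecchi \cite{FMV} that
Chow polynomials of Bruhat intervals are $\gamma$-positive, and we bound
the coefficients of $\tpsi_{u,v}$ from below by products of coefficients
of subintervals.

The proof is modelled on Stanley's shelling argument \cite{Stanley} and
Lee's sweeping formula \cite{Lee} for the $\bc\bd$-index of a polytope.
In that setting $g$ is the $\bc\bd$-index of a hyperplane section, which
is swept in turn by a second linear function. The paths in a Bruhat
graph need not come from a polytope, but a second linear function is
still available on the roots. We use it to rotate the reflection order
through half a turn. The order then changes along dihedral subgroups
only, and each change makes a non-negative contribution to $g$.

Section~2 fixes notation and describes the dihedral subgroups. The
rotation is carried out in Section~3, and the main theorem is deduced
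from it in Section~4. The last two sections treat the flip condition and
the lower bounds.

\section{The complete $\bc\bd$-index and flipclasses}

Let $(W,S)$ be a Coxeter system with length function $l$ and set of
reflections $\cR$; see \cite{Bjorner-Brenti}. Every Bruhat interval lies
in a finitely generated standard parabolic subgroup, so we take $S$ to
be finite. The Bruhat graph has an edge $x\prec y$, with label
$x^{-1}y$, whenever $x^{-1}y\in\cR$ and $l(x)<l(y)$. All paths are
directed. Two consecutive labels of a path are never equal.

Let $\alpha_t$ be the positive root of $t\in\cR$ in the geometric
representation, and let $h$ be the linear function equal to $1$ on the
simple roots. We identify $t$ with the point $\alpha_t/h(\alpha_t)$ of
the affine space $E=\{h=1\}$. Different reflections give different
points. A {\em reflection order} \cite{Dyer-S} is a total order on $\cR$
that is monotone along every line in $E$.

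Fix a total order on the labels. A path $\pi$ with labels
$t_1,\ldots,t_k$, $k\geq 1$, has the word
$w(\pi)=\beta_1\cdots\beta_{k-1}$ in the non-commuting letters $A,D$,
where $\beta_i=A$ if $t_i<t_{i+1}$ and $\beta_i=D$ otherwise. We write
$t(\pi)=t_1$ for its first label. Put $\bc=A+D$ and $\bd=AD+DA$. By
\cite{BB}, for a reflection order the sum
\[ \tpsi_{u,v}=\sum_{\pi \text{ from } u \text{ to } v} w(\pi)\]
is a polynomial in $\bc$ and $\bd$, and it is the same for all
reflection orders. This is the {\em complete $\bc\bd$-index}. We write
$[M]\psi$ for the coefficient of a $\bc\bd$-monomial $M$ in a
$\bc\bd$-polynomial $\psi$.

A bar denotes the automorphism of $\ZZ\langle A,D\rangle$ that exchanges
$A$ and $D$. It fixes $\bc$ and $\bd$. If $\xi=f+Ag$ with
$\bc\bd$-polynomials $f$ and $g$, then
\begin{equation}\label{eq-unique}
\xi-\overline{\xi}=(A-D)g,
\end{equation}
so $f$ and $g$ are determined by $\xi$.

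\begin{definition}
Let $R\subset\cR$ be finite. A subset $J\subset R$ is a {\em cut} if
some affine function on $E$ is positive on $J$ and negative on
$J^c=R\setminus J$. A total order on $R$ is {\em separable} if all its
final segments are cuts. A reflection order is {\em separable} if its
restriction to every finite set is separable.
\end{definition}

The reverse of a separable order is separable. To construct such orders,
choose affine functions $p_1,\ldots,p_n$ that together distinguish the
points of $E$, and order $\cR$ lexicographically by $(p_1,\ldots,p_n)$.
This order is monotone along lines. On a finite set it is the order by
the values of $p_1+\varepsilon p_2+\cdots+\varepsilon^{n-1}p_n$ for
small $\varepsilon>0$, hence it is separable. For $y\in W$, the affine
function
\begin{equation}\label{eq-inv}
t\mapsto h(y\alpha_t)/h(\alpha_t)
\end{equation}
is negative on $N(y)=\{t\in\cR \mid l(yt)<l(y)\}$ and positive on the
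other reflections. When $W$ is finite, every initial segment of a
reflection order has the form $N(y)$ \cite[\S2]{Dyer-S}. So all
reflection orders of a finite group are separable.

We need the following results of Dyer
(\cite[Theorem~1.4 and \S3]{Dyer-B}, \cite[\S2]{Dyer-S}). Let
$\lambda\subset E$ be an oriented line that contains at least two
reflections. The group $W_\lambda$ generated by $\cR\cap\lambda$ is
dihedral, of order $2m\leq\infty$, and its set of reflections is
$\cR\cap\lambda$. It has Coxeter generators $a,b$ such that the order
along $\lambda$ is
\[ a<aba<ababa<\cdots<bab<b.\]
Every coset $xW_\lambda$ contains an element $x_0$ such that
$z\mapsto x_0z$ is a label-preserving isomorphism from the Bruhat graph
of $(W_\lambda,\{a,b\})$ to the subgraph induced on the coset.

Suppose that $z\in W_\lambda$ is neither the identity nor the longest
element. We call $y=x_0z$ {\em rising} if the reduced word of $z$ in
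$a,b$ ends with $a$, and {\em falling} if it ends with $b$. The
{\em partner} of $y$ is $y^*=x_0z^*$, where $z^*$ is the other element
of $W_\lambda$ with the same length in $a,b$ as $z$. One of $y,y^*$ is
rising and the other is falling.

\begin{lemma}\label{lem-dih}
Consider only edges with labels on $\lambda$, and compare labels by the
orientation of $\lambda$.
\begin{enumerate}
\item If $x\prec y\prec z$, then either $y$ is rising and the two labels
increase, or $y$ is falling and they decrease. Moreover,
$x\prec y^*\prec z$.
\item If $x\prec y$ and $x\prec y'$, with $y$ rising and $y'$ falling,
then the first edge has the smaller label.
\item If $y\prec z$ and $y'\prec z$, with $y$ rising and $y'$ falling,
then the first edge has the larger label.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $W=W_\lambda$. Then $x\prec y$ if and only if
$l(y)-l(x)$ is positive and odd, which gives the last claim in (1).

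Let $a_i=(ab)^{i-1}a$ and $b_i=(ba)^{i-1}b$ be the $i$-th reflections
from the beginning and from the end. Then $a_i<b_j$ whenever
$i+j\leq m$. Encode a falling element by minus its length and any other
element by its length, working modulo $2m$ if $m$ is finite. Right
multiplication by $a$ is $k\mapsto 1-k$, and by $b$ it is
$k\mapsto -1-k$. Hence $a_i$ acts as $k\mapsto 2i-1-k$ and $b_j$ acts as
$k\mapsto 1-2j-k$. For codes in the range $-m<x,y\leq m$, the label of
an edge $x\prec y$ is therefore
\[ a_{(1+x+y)/2}\ \text{ if } y>0, \qquad
   b_{(1-x-y)/2}\ \text{ if } y<0.\]

In (1), the vertex $y$ is neither the identity nor the longest element,
and by symmetry we may take it to be rising. If $z>0$, the labels
increase because $x<z$. If $z<0$, they are $a_i,b_j$ with
$i+j=1+(x-z)/2\leq m$, so again they increase. In (2), the labels are
$a_i,b_j$ with $i+j=1+(y-y')/2\leq m$. For (3), the formula shows that
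for fixed $z$ the label of $y\prec z$ increases with the integer $y$.
\end{proof}

Let $y$ be an interior vertex of a path. The two labels at $y$ span a
line. An {\em elementary flip} replaces $y$ by its partner with respect
to this line. The new labels span the same line, so the operation is an
involution. The equivalence classes of paths under elementary flips are
the {\em flipclasses} of \cite{EM,EMS}. Paths in one flipclass have the
same endpoints and the same number of edges.

\begin{example}\label{ex-ten}
We use the interval $[2134,4321]$ in $S_4$, as in \cite{Karu}. Number
the reflections $(12),(13),(14),(23),(24),(34)$ from $1$ to $6$; this is
a reflection order. Ten paths from $2134$ to $4321$ have three edges.
Their labels are
\[ 235,\ 251,\ 521,\ 514,\ 354,\ 346,\ 436,\ 462,\ 652,\ 625.\]
Neighbours in this cyclic list differ by an elementary flip, so the
paths form one flipclass. Their words add up to $2\bc^2+\bd$.
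\end{example}

\section{Rotation of a reflection order}

From now on we fix $u<v$. Let $\Gamma$ be the Bruhat graph restricted to
$[u,v]$ and let $R$ be the finite set of its labels. Cuts are taken in
$R$. An elementary flip of a path in $\Gamma$ is again a path in
$\Gamma$.

Let $\cC$ be the free abelian group on the flipclasses $[\pi]$ of paths
in $\Gamma$. We allow arbitrary endpoints, and we include the path $e_x$
without edges at each vertex $x$. Define $[\pi][\pi']$ to be the class
of the concatenation if $\pi'$ starts where $\pi$ ends, and zero
otherwise. This makes $\cC$ a ring with unit $\sum_x e_x$, graded by the
number of edges.

For $t\in R$, let $X_t\in\cC$ be the sum of all edges with label $t$.
Then $X_t^2=0$. For an ordered subset $K=\{t_1<\cdots<t_k\}$ of $R$, put
\[ U(K)=(1+X_{t_1})\cdots(1+X_{t_k}),\qquad
   \oU(K)=(1+X_{t_k})\cdots(1+X_{t_1}).\]
These are the sums of the ascending and of the descending paths with
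labels in $K$, the paths $e_x$ included. We also write
$X_K=\sum_{t\in K}X_t$ and $K_{>t}=\{s\in K\mid s>t\}$.

The first part of the next lemma is a form of the Yang--Baxter equation
for Bruhat operators; compare \cite{Dyer-S,BFP}. The second part is the
source of all positivity in this article.

\begin{lemma}\label{lem-line}
Let $B=R\cap\lambda$ for a line $\lambda$, ordered by an orientation of
$\lambda$, and suppose that $|B|\geq 2$.
\begin{enumerate}
\item $U(B)=\oU(B)$.
\item If $B$ is the disjoint union of an initial segment $I$ and a final
segment $J$, then
\[ U(B)+1-U(J)-\oU(I)\]
is a sum of elements $[\pi]\,U(B_{>t})$, where $\pi$ is a path with two
edges and $t\in B$.
\end{enumerate}
\end{lemma}

Here and below, such a sum may be empty or have repeated terms.

\begin{proof}
By Lemma~\ref{lem-dih}(1), a path with labels in $B$ is ascending if and
only if all its interior vertices are rising, and descending if and only
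if they are all falling. Replacing the interior vertices by their
partners, one at a time, gives a bijection between these two kinds of
paths that preserves flipclasses. This proves (1).

Call the element in (2) $\Delta$. It is enough to write each $e_x\Delta$
in the required form. By Lemma~\ref{lem-dih}(2), at least one of the
following holds:
\begin{itemize}
\item[(a)] no edge from $x$ with label in $I$ ends at a falling vertex;
\item[(b)] no edge from $x$ with label in $J$ ends at a rising vertex.
\end{itemize}
In case (a), a descending path from $x$ with labels in $I$ has at most
one edge. Since $(1+X_t)^{-1}=1-X_t$, the inverse of $U(I)$ is obtained
from $\oU(I)$ by changing the sign in odd degrees. Thus
\[ e_x\oU(I)=e_x(1+X_I),\qquad
   e_xU(J)=e_xU(I)^{-1}U(B)=e_x(1-X_I)U(B),\]
and so $e_x\Delta=e_xX_I\,(U(B)-1)$. In case (b), we reverse the
orientation and use (1) to get $e_x\Delta=e_xX_J\,(U(B)-1)$. In both
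cases we finish by substituting
\[ U(B)-1=\sum_{t\in B}X_t\,U(B_{>t}).\qedhere\]
\end{proof}

We now describe the rotation. It is the circular sequence of Goodman and
Pollack \cite{GP} for a projection of $R$ to a plane. Let $p$ be an
affine function that is injective on $R$. Call an affine function $q$
{\em generic for $p$} if $1,p,q$ are linearly independent as functions
on each non-collinear triple in $R$. This excludes finitely many
hyperplanes in the space of affine functions, because on such a triple
$p$ is not constant and $q$ can take arbitrary values.

For generic $q$, put $q_r=q+rp$, where $r\in\RR$. Two given points of
$R$ have the same value of $q_r$ for exactly one $r$. We call these
finitely many numbers $r$ {\em critical}. For any other $r$, the values
of $q_r$ define a separable order $\cO_r$ on $R$. It stays constant
between critical numbers. It is the order by increasing $p$ for
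$r\gg0$, and by decreasing $p$ for $r\ll0$.

Let $r_0$ be critical, and let $B_1,\ldots,B_n$ be the level sets of
$q_{r_0}$ on $R$, listed by increasing value. We call them the
{\em blocks} at $r_0$. By genericity a block contains no non-collinear
triple. If it has more than one point, then $q_{r_0}$ is constant on the
line $\lambda$ that it spans, so the block equals $R\cap\lambda$. For
$r$ close to $r_0$, the order $\cO_r$ lists $B_1,\ldots,B_n$ in turn.
Each block is ordered by decreasing $p$ if $r<r_0$, and by increasing
$p$ if $r>r_0$.

\begin{lemma}\label{lem-L}
For every cut $J$ there is an element $L_J\in\cC$ such that $U(J)=L_J$
in every separable order on $R$ that has $J$ as a final segment.
\end{lemma}

For finite $W$ and $J=R$, compare \cite[Theorem~5.1]{EMS}.

\begin{proof}
Say that an affine function {\em represents} $J$ if it is injective on
$R$, positive on $J$ and negative on $J^c$. Every cut has such a
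function. Suppose that $p$ and $q$ both represent $J$. After a small
perturbation, which changes neither its signs nor its order on $R$, the
function $q$ is generic for $p$. For $r\geq0$, the function $q_r$ is
positive on $J$ and negative on $J^c$, so $J$ is a union of blocks at
every positive critical number. By Lemma~\ref{lem-line}(1), the product
$U(J)$ is the same for $r=0$ and for $r\gg0$, that is, for the orders
defined by $q$ and by $p$. Let $L_J$ be this common value.

Next suppose that $J$ and $J\cup\{t\}$ are both cuts, with $t\notin J$.
A convex combination of functions representing them is zero at $t$,
positive on $J$ and negative on the rest of $R$. Perturb it to a
function $p$ that keeps these properties and is injective on $R$. For
small $\varepsilon>0$, the functions $p-\varepsilon$ and $p+\varepsilon$
represent the two cuts and define the same order. Hence
$L_{J\cup\{t\}}=(1+X_t)L_J$. The lemma follows by applying this to the
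successive final segments of a separable order, starting from
$L_\emptyset=1$.
\end{proof}

\begin{theorem}\label{thm-rot}
For every cut $J$ there are finitely many paths $\pi_i$ with two edges
and cuts $J_i$ such that
\[ L_R+L_\emptyset-L_J-L_{J^c}=\sum_i\,[\pi_i]\,L_{J_i}.\]
\end{theorem}

\begin{proof}
Put $I=J^c$. Choose $p$ representing $J$, and $q$ generic for $p$. For
non-critical $r$, let $\Sigma(r)\in\cC$ be the sum of the paths that are
ascending for $\cO_r$, have at least one edge, and have their first
label in $I$. For $r\gg0$ the set $J$ is a final segment, so
$\Sigma(r)=L_R-L_J$. For $r\ll0$ the set $I$ is a final segment, so
$\Sigma(r)=L_I-1$. The left hand side of the theorem is therefore the
sum of the jumps of $\Sigma$ at the critical numbers.

Let $B_1,\ldots,B_n$ be the blocks at a critical number $r_0$, each
ordered by increasing $p$. Then $B_j\cap I$ precedes $B_j\cap J$. Using
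Lemma~\ref{lem-line}(1), put
\[ Z_j=U(B_{j+1})\cdots U(B_n)=\oU(B_{j+1})\cdots\oU(B_n).\]
The paths with first label in $B_j\cap I$ contribute to $\Sigma(r)$ the
element
\begin{align*}
&\big(U(B_j)-U(B_j\cap J)\big)Z_j &&\text{for $r$ just above $r_0$,}\\
&\big(\oU(B_j\cap I)-1\big)Z_j &&\text{for $r$ just below $r_0$.}
\end{align*}
So the jump at $r_0$ is
\[ \sum_j\big(U(B_j)+1-U(B_j\cap J)-\oU(B_j\cap I)\big)Z_j.\]
Blocks with one point contribute zero. By Lemma~\ref{lem-line}(2), any
other block contributes a sum of elements $[\pi]\,U((B_j)_{>t})Z_j$,
where $\pi$ has two edges. By Lemma~\ref{lem-L}, we have
$U((B_j)_{>t})Z_j=L_{J'}$, where $J'$ is the set of labels that follow
$t$ in $\cO_r$ for $r$ just above $r_0$.
\end{proof}

\begin{example}
In Example~\ref{ex-ten}, take $I=\{1,2,3\}$. One rotation passes through
the orders
\[ 654321,\ 456321,\ 452361,\ 425316,\ 421356,\ 124356,\ 123456.\]
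Among the ten paths, those that are ascending and start in $I$ form the
sets
\[ \emptyset,\ \emptyset,\ \emptyset,\ \{251\},\ \{235\},\ \{235\},\
   \{235,346\}.\]
A single path may stop being ascending, but the number of paths never
drops.
\end{example}

\section{Non-negativity of the coefficients}

We can now prove the main result.

\begin{theorem}\label{thm-main}
Let $u<v$ in any Coxeter group, and let $C$ be a flipclass of paths from
$u$ to $v$. Fix a separable reflection order.
\begin{enumerate}
\item The sum $\sum_{\pi\in C}w(\pi)$ is a $\bc\bd$-polynomial with
non-negative coefficients. It is the same for all separable reflection
orders.
\item For every reflection $t$ there are $\bc\bd$-polynomials $f$ and
$g$ with non-negative coefficients such that
\[ \sum_{\pi\in C,\ t(\pi)\leq t}w(\pi)=f+Ag.\]
\end{enumerate}
\end{theorem}

We first record two consequences. Separable reflection orders always
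exist, so summing (1) over the flipclasses proves the conjecture of
Billera and Brenti.

\begin{corollary}\label{cor-BB}
For all $u<v$ in any Coxeter group, every coefficient of
$\tpsi_{u,v}(\bc,\bd)$ is non-negative. \qed
\end{corollary}

Let $\rho=l(v)-l(u)$. By \cite[Theorem~6.5]{FMV}, the Chow polynomial of
$[u,v]$ is
\[ H_{u,v}(z)=\sum_\pi z^{(\rho-k(\pi))/2+\operatorname{des}(\pi)},\]
where $\pi$ runs over the paths from $u$ to $v$, with $k(\pi)$ edges and
$\operatorname{des}(\pi)$ descents. This polynomial is unimodal
\cite{FMV}, and it is the Hilbert series of a ring with the hard
Lefschetz property \cite{GGZZ}. The following stronger form of
unimodality is \cite[Conjecture~1.11]{FMV}. Its reduction to
Corollary~\ref{cor-BB} is also due to \cite{FMV}.

\begin{corollary}
The polynomial $H_{u,v}(z)$ is $\gamma$-positive, that is, a
non-negative combination of the polynomials $z^j(1+z)^{\rho-1-2j}$.
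\end{corollary}

\begin{proof}
Substitute $A=1$ and $D=z$ in $\tpsi_{u,v}$, so that $\bc=1+z$ and
$\bd=2z$, and multiply the terms that come from degree $n$ by
$z^{(\rho-1-n)/2}$. The result is $H_{u,v}(z)$, and each
$\bc\bd$-monomial becomes a positive multiple of some
$z^j(1+z)^{\rho-1-2j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We work in the ring $\cC\otimes\ZZ\langle A,D\rangle$, in which the
elements of $\cC$ commute with $A$ and $D$. An element of this ring is a
family of $AD$-polynomials, one for each flipclass. We call it a
{\em $\bc\bd$-element} if all of them are $\bc\bd$-polynomials, and
{\em non-negative} if moreover all their $\bc\bd$-coefficients are
non-negative. Degrees refer to the grading of $\cC$, and the bar acts on
the second factor. A left factor $A-D$ can be cancelled from an
equation.

Take a separable order on $R$ with a final segment $J$. Summing over all
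paths in $\Gamma$ with at least one edge, put
\[ \phi=\sum_\pi[\pi]\,w(\pi),\qquad
   \phi_J^-=\sum_{t(\pi)\notin J}[\pi]\,w(\pi),\qquad
   \phi_J^+=\sum_{t(\pi)\in J}[\pi]\,w(\pi),\]
and let
\[ \Lambda_J=1+D\phi_J^-+A\phi_J^+.\]
In $\Lambda_J$, each word has an extra first letter, which compares the
first label with the position of the cut. From the definition,
\begin{equation}\label{eq-diff}
\Lambda_R-\Lambda_J=(A-D)\phi_J^-.
\end{equation}
Removing the first edge of each path gives
\begin{equation}\label{eq-first}
\phi_J^-=\sum_{s\notin J}X_s\,\Lambda_{R_{>s}}.
\end{equation}

\begin{lemma}\label{lem-words}
The element $\phi$ does not depend on the separable order, and
$\Lambda_J,\phi_J^-,\phi_J^+$ depend only on the cut $J$. We have
$\overline{\phi}=\phi$ and $\phi_J^+=\overline{\phi_{J^c}^-}$. With
$\pi_i$ and $J_i$ as in Theorem~\ref{thm-rot},
\begin{equation}\label{eq-second}
\phi_J^--\overline{\phi_J^-}=(A-D)\sum_i\,[\pi_i]\,\Lambda_{J_i}.
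\end{equation}
\end{lemma}

\begin{proof}
Let $\theta:\cC\to\cC\otimes\ZZ\langle A,D\rangle$ be the ring
homomorphism that multiplies elements of degree $k$ by $(A-D)^k$. We
claim that
\begin{equation}\label{eq-theta}
\Lambda_J=\theta(L_J)\,(1+D\phi).
\end{equation}
A path with $k$ edges appears in $\Lambda_J$ with a word
$\beta_0\cdots\beta_{k-1}$. Write $\beta_j=D+\chi_j(A-D)$, where
$\chi_j$ is $1$ if $\beta_j=A$ and $0$ otherwise. Expanding from the
left, we get
\begin{align*}
\beta_0\cdots\beta_{k-1}={}&\chi_0\cdots\chi_{k-1}(A-D)^k\\
&+\sum_{j=0}^{k-1}\chi_0\cdots\chi_{j-1}(A-D)^j\,D\,
\beta_{j+1}\cdots\beta_{k-1}.
\end{align*}
Here $\chi_0\cdots\chi_{j-1}=1$ exactly when the first $j$ edges form an
ascending path with labels in $J$, and $\beta_{j+1}\cdots\beta_{k-1}$ is
the word of the remaining $k-j$ edges. Summing over all paths proves
\eqref{eq-theta}.

For $J=R$, equation \eqref{eq-theta} reads
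\[ (A-D)\phi=(\theta(L_R)-1)(1+D\phi).\]
This determines $\phi$ from $L_R$, degree by degree, so $\phi$ does not
depend on the order. By \eqref{eq-theta} and \eqref{eq-diff}, the
elements $\Lambda_J$, $\phi_J^-$ and $\phi_J^+=\phi-\phi_J^-$ depend
only on $J$. Reversing the order exchanges $A$ with $D$ and makes $J^c$
a final segment. Hence $\overline\phi=\phi$,
$\phi_J^+=\overline{\phi^-_{J^c}}$ and
$\Lambda_{J^c}=\overline{\Lambda_J}$.

Finally, apply the map $\xi\mapsto\theta(\xi)(1+D\phi)$ to
Theorem~\ref{thm-rot}. The result is
\[ (\Lambda_R-\Lambda_J)+\overline{(\Lambda_R-\Lambda_J)}
   =(A-D)^2\sum_i\,[\pi_i]\,\Lambda_{J_i}.\]
By \eqref{eq-diff}, the left hand side equals
$(A-D)(\phi_J^--\overline{\phi_J^-})$. Cancelling $A-D$ gives
\eqref{eq-second}.
\end{proof}

We now show by induction on the degree, for all cuts $J$ at once, that
\[ \Lambda_J=P_J+AQ_J,\]
where $P_J$ and $Q_J$ are $\bc\bd$-elements and $P_J$ is non-negative.
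In degree $0$ we take $P_J=1$ and $Q_J=0$. Assume the claim in degrees
less than $k$. The following computation takes place in degrees at most
$k$.

Choose a separable order with final segment $J$. Since $X_s$ has degree
$1$, equation \eqref{eq-first} gives
\begin{equation}\label{eq-f}
\phi_J^-=f_J+Ag_J,\qquad f_J=\sum_{s\notin J}X_s\,P_{R_{>s}},
\end{equation}
where $f_J$ and $g_J$ are $\bc\bd$-elements and $f_J$ is non-negative.
By \eqref{eq-unique} and \eqref{eq-second},
\[ g_J=\sum_i\,[\pi_i]\,\Lambda_{J_i}
      =\sum_i\,[\pi_i]\,P_{J_i}+A\sum_i\,[\pi_i]\,Q_{J_i}.\]
But $g_J$ is itself a $\bc\bd$-element, and expressions of the form
$f+Ag$ are unique. Therefore
\[ g_J=\sum_i\,[\pi_i]\,P_{J_i},\]
and $g_J$ is non-negative.

The same applies to $J^c$, so Lemma~\ref{lem-words} gives
$\phi_J^+=f_{J^c}+Dg_{J^c}$. From
$0=\phi-\overline\phi=(A-D)(g_J-g_{J^c})$ we get $g_{J^c}=g_J$. It
follows that
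\begin{equation}\label{eq-phi}
\phi=f_J+f_{J^c}+\bc\,g_J
\end{equation}
and
\[ \Lambda_J=1+Df_J+Af_{J^c}+\bd\,g_J.\]
Since $D=\bc-A$, we may take
\begin{equation}\label{eq-P}
P_J=1+\bc f_J+\bd\,g_J,\qquad Q_J=f_{J^c}-f_J.
\end{equation}
This $P_J$ is non-negative, which completes the induction.

Thus $f_J$ and $g_J$ are non-negative in all degrees. Part (1) of the
theorem is the component of \eqref{eq-phi} at $C$, together with
Lemma~\ref{lem-words}. Part (2) is the component of \eqref{eq-f} at $C$,
for $J=R_{>t}$.
\end{proof}

The next example shows that the proof has to use more than the existence
of a $\bc\bd$-index.

\begin{example}
Ehrenborg and Readdy \cite{ER} call a labelled acyclic digraph balanced
if each of its intervals has equally many ascending and descending paths
of every length. They conjecture that the $\bc\bd$-index of such a graph
is non-negative when the labels are linearly ordered. List the six
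maximal chains of the Boolean lattice of rank $3$ cyclically, so that
neighbours share alternately their last and their first edge, and give
them the labels
\[ 123,\ 543,\ 535,\ 345,\ 321,\ 131.\]
Every interval of rank $2$ has one ascending and one descending chain,
and the whole lattice has two of each. So the labelling is balanced. The
words add up to $2AA+AD+DA+2DD=2\bc^2-\bd$, hence non-negativity fails
in this generality.
\end{example}

\section{The flip condition}

We recall the sets $T_M(x,v)$ of \cite[\S4]{Karu} in recursive form.
They consist of paths from $x$ to $v$ and depend on a reflection order.
The sets built from the reverse order are denoted by $\oT_M(x,v)$.

For $M=1$, the set consists of the edge $x\prec v$ if this edge exists,
and it is empty otherwise. A longer path consists of an edge $x\prec y$
with some label $s$, followed by a path $\pi$. It belongs to
\begin{enumerate}
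\item $T_{\bc M}(x,v)$ if $\pi\in T_M(y,v)$ and $s<t(\pi)$;
\item $T_{\bd M}(x,v)$ if $\pi\in T_{\bc M}(y,v)$ and
$t(\pi)<s<t(F\pi)$.
\end{enumerate}
Here, for a monomial $N$, the map $F:T_N(y,v)\to\oT_N(y,v)$ is the
bijection that preserves the lexicographic order of label sequences,
taken in the given reflection order on both sides. It is defined only
when the two sets have the same size. For the reverse order its role is
played by $F^{-1}$. The {\em strong flip condition} says that
$t(\pi)\leq t(F\pi)$ for all $\pi$ in the sets $T_{\bc M}(y,v)$.

\begin{theorem}\label{thm-flip}
For a separable reflection order, the sets $T_M$ are all defined, the
strong flip condition holds, and
\[ |T_M(u,v)|=[M]\tpsi_{u,v}\]
for all $u<v$ and all $\bc\bd$-monomials $M$. In particular, this is
true for every reflection order of a finite Coxeter group.
\end{theorem}

Karu \cite[\S5]{Karu} reduced this statement to the non-negativity of
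$g$ in Theorem~\ref{thm-main}. We include the deduction in our notation.

\begin{proof}
For a $\bc\bd$-element $\xi$ and $u\leq x<v$, let $[M]_x\,\xi$ be the
coefficient of $M$, summed over the flipclasses from $x$ to $v$. We
prove by induction on the degree of $M$ that, for all $x$ and all final
segments $J$ of $R$,
\begin{equation}\label{eq-count}
\begin{aligned}
|\{\pi\in\oT_M(x,v)\mid t(\pi)\notin J\}|&=[M]_x\,f_J,\\
|\{\pi\in T_M(x,v)\mid t(\pi)\in J\}|&=[M]_x\,f_{J^c}.
\end{aligned}
\end{equation}

Suppose that \eqref{eq-count} holds for $M$. Since $f_\emptyset=\phi$,
both $T_M(x,v)$ and $\oT_M(x,v)$ have $[M]\tpsi_{x,v}$ elements, so $F$
is defined. By \eqref{eq-phi}, the number of paths with first label
outside $J$ in $T_M(x,v)$ exceeds the same number for $\oT_M(x,v)$ by
$[M]_x\,\bc g_J\geq0$. As this holds for all $J$, the $i$-th path of
$T_M(x,v)$ starts with a label no larger than the $i$-th path of
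$\oT_M(x,v)$ does. Thus $t(\pi)\leq t(F\pi)$, and
\begin{equation}\label{eq-cross}
|\{\pi\in T_M(x,v)\mid t(\pi)\notin J,\ t(F\pi)\in J\}|
=[M]_x\,\bc g_J.
\end{equation}

It remains to prove \eqref{eq-count}. By \eqref{eq-f} and \eqref{eq-P},
\[ f_J=\sum_{s\notin J}X_s\big(1+\bc f_{R_{>s}}+\bd\,g_{R_{>s}}\big).\]
The three terms count the paths with first label $s$ in $\oT_1$, in
$\oT_{\bc M}$ and in $\oT_{\bd M}$, respectively. This is clear for the
first term. For the second we use \eqref{eq-count} for $M$, and for the
third we use \eqref{eq-cross} for $\bc M$. In both cases the label that
follows $s$ cannot equal $s$, so the inequalities are strict, as the
definition requires. This proves the first line of \eqref{eq-count}. The
second line is the first one for the reverse order.
\end{proof}

\section{Lower bounds from subintervals}

The last result is an analogue of the monotonicity of the $\bc\bd$-index
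of polytopes, proved by Billera and Ehrenborg \cite{BE}. For powers of
$\bc$ it is a known inequality between coefficients of
$\widetilde R$-polynomials; compare \cite{Blanco-S}.

\begin{theorem}
Let $u<y<v$ in any Coxeter group. For all $\bc\bd$-monomials $M_1$ and
$M_2$,
\[ [M_1\bc M_2]\tpsi_{u,v}\ \geq\
   [M_1]\tpsi_{u,y}\cdot[M_2]\tpsi_{y,v}.\]
\end{theorem}

\begin{proof}
Let $\langle\ ,\ \rangle$ be the bilinear form in which the
$AD$-monomials are orthonormal. For an $AD$-polynomial $Z$ and a
$\bc\bd$-monomial $K$,
\[ \langle Z\,D(A^{n+1}-D^{n+1}),K\rangle=
\begin{cases}\langle Z,K'\rangle&\text{if $K=K'\bd\bc^n$,}\\
0&\text{otherwise.}\end{cases}\]
Indeed, we may assume that $\deg K\geq n+2$. If $K$ ends with a
$\bc\bd$-monomial of degree $n+1$, the pairing vanishes because that
monomial is fixed by the bar. Otherwise $K=K'\bd K''$ with $K''$ of
degree $n$, and the pairing is
$\langle Z,K'\rangle\langle A^n,K''\rangle$.

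For $N=\bd\bc^{n_1}\cdots\bd\bc^{n_r}$, with $r\geq0$, let $N^\sharp$ be
obtained by replacing each factor $\bd\bc^n$ with $D(A^{n+1}-D^{n+1})$.
Similarly, for $M=\bc^{m_1}\bd\cdots\bc^{m_{r'}}\bd$, with $r'\geq0$,
let $M^\flat$ be obtained by replacing each factor $\bc^m\bd$ with
$(A^{m+1}-D^{m+1})D$. The formula above and its mirror image show that
every $\bc\bd$-polynomial $\psi$ satisfies
\begin{equation}\label{eq-pair}
[M\bc^kN]\psi=\langle M^\flat A^kN^\sharp,\psi\rangle.
\end{equation}

Fix a separable reflection order and apply \eqref{eq-pair} to
$\tpsi_{u,v}$. Cut each path into three pieces with $\deg M$, $k+1$ and
$\deg N$ edges. We get
\begin{equation}\label{eq-three}
[M\bc^kN]\tpsi_{u,v}=\sum_\pi\mu(\pi)\,\nu(\pi),
\end{equation}
where $\pi$ runs over the ascending paths in $\Gamma$ with $k+1$ edges.
Here $\nu(\pi)$ is the sum of $\langle N^\sharp,w(\sigma)\rangle$ over
the paths $\sigma$ that begin with the last edge of $\pi$ and end at
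$v$. Likewise, $\mu(\pi)$ is the sum of
$\langle M^\flat,w(\sigma)\rangle$ over the paths $\sigma$ that begin at
$u$ and end with the first edge of $\pi$.

These numbers are non-negative. Suppose that $\pi$ ends at $z$ with last
label $s$, and let $J=R_{>s}$. Then $\nu(\pi)$ is the pairing of
$N^\sharp$ with $\Lambda_J=P_J+AQ_J$, summed over the flipclasses from
$z$ to $v$. No monomial of $N^\sharp$ begins with $A$. So by
\eqref{eq-pair}, $\nu(\pi)$ is a sum of coefficients of $N$ in $P_J$,
and $\nu(\pi)\geq0$. To treat $\mu$, reverse all edges of $\Gamma$ and
exchange the terms rising and falling. This preserves part (1) of
Lemma~\ref{lem-dih} and exchanges parts (2) and (3). The proof that
$P_J$ is non-negative used only this lemma and the fact that $\Gamma$ is
a finite acyclic graph in which consecutive labels differ. It therefore
applies to the reversed graph. If we also reverse the reflection order,
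every word is read backwards, and the argument for $\nu$ gives
$\mu(\pi)\geq0$.

Now write $M_1=M\bc^i$ and $M_2=\bc^jN$, with $M$ and $N$ as above, and
put $k=i+j+1$. Choose a lexicographic reflection order whose first
function is \eqref{eq-inv}. In this order every edge that enters $y$ has
a smaller label than every edge that leaves $y$. Hence an ascending path
to $y$ with $i+1$ edges, followed by an ascending path from $y$ with
$j+1$ edges, is always ascending. Keep only these paths in
\eqref{eq-three}. Their contribution is a product of two sums. The first
sum is \eqref{eq-three} for the interval $[u,y]$ and the monomial
$M\bc^i$, and the second is \eqref{eq-three} for $[y,v]$ and $\bc^jN$.
The discarded terms are non-negative, so the inequality follows.
\end{proof}

\end{document}
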